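\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Rd}{\mathcal R}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Dominant Energy and Uniform Limits of Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the dominant energy condition is preserved when smooth Lorentzian metrics converge locally uniformly to a smooth limit, in every spacetime dimension at least four. No bound on derivatives, gauge condition or symmetry is assumed. This is the spacetime counterpart of Gromov's $C^0$ theorem for nonnegative scalar curvature. In particular, every smooth uniform limit of vacuum spacetimes satisfies the dominant energy condition.
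\end{abstract}

\maketitle

\section{Introduction}

Scalar curvature involves two derivatives of a Riemannian metric, and yet its sign survives uniform convergence. Gromov \cite{Gromov} discovered this as an application of his comparison theorem for cubes: if smooth metrics of nonnegative scalar curvature converge in $C^0$ to a smooth metric, then the limit has nonnegative scalar curvature. Bamler \cite{Bamler} found a second proof by Ricci flow, and the result has been developed further in \cite{BG, Lee, MY}. For the comparison theory of more general polyhedra, see \cite{Li, WXY, Brendle, Bi}.

Miao and Piubello \cite{MP} gave a physical meaning to the quantity behind this theory. They showed that
\be \label{eq-poly}
-\int_{\text{faces}} H \, d\sigma + \int_{\text{edges}} (\alpha - \bar\alpha) \, d\mu ,
\ee
formed from the mean curvature $H$ and the dihedral angle defect $\alpha-\bar\alpha$ of a large coordinate polyhedron, tends to a positive multiple of the ADM mass. From this viewpoint, Gromov's theorem says that positivity of energy on a time-symmetric slice can be read from the metric without differentiating it.

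In general relativity the metric is Lorentzian, and positivity of energy is expressed by the dominant energy condition. Polyhedral comparison theorems under this condition were proved by Tsang \cite{Tsang} and by B\"ar, Brendle, Chow and Hanke \cite{BBCH}. Their hypotheses involve the second fundamental form of a slice. This is a derivative of the spacetime metric, so uniform convergence does not control it.

The main result of this paper is that Gromov's theorem nevertheless holds for spacetimes.

\begin{thm} \label{thm-main}
Let $M$ be a manifold of dimension $n+1$ with $n\ge3$. Let $g_i$ be smooth Lorentzian metrics on $M$ that converge locally uniformly to a smooth Lorentzian metric $g$. If every $g_i$ satisfies the dominant energy condition, then so does $g$.
\end{thm}

Several comments are in order.

\begin{remark}
If $g$ violates the dominant energy condition at a point, then so does every smooth metric that is uniformly close enough to $g$ near that point. For instance, no open piece of anti-de Sitter space is a uniform limit of Ricci-flat spacetimes.
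\end{remark}

\begin{remark}
The theorem cannot be proved by working on one slice. On a compact set, any Riemannian metric $h$, paired with $k=Nh$ for a large constant $N$, is an initial data set satisfying the dominant energy condition.
\end{remark}

Our terminology is as follows.

\begin{definition}
A symmetric $2$-tensor $S$ on $(M,g)$ is \emph{dominant} if $S(X,Y)\ge0$ whenever $X$ and $Y$ are causal vectors in the same half of the light cone. The metric $g$ satisfies the \emph{dominant energy condition} if its Einstein tensor $G_g=\mathrm{Ric}_g-\frac12R_g\,g$ is dominant.
\end{definition}

Theorem \ref{thm-main} is the case $T_i=0$ of the next statement.

\begin{thm} \label{thm-T}
Let $g_i\to g$ locally uniformly, where $g_i$ and $g$ are smooth Lorentzian metrics on $M^{n+1}$, $n\ge3$. Let $T_i$ be continuous symmetric $2$-tensors that are locally uniformly bounded and converge as distributions to a continuous tensor $T$. If $G_{g_i}-T_i$ is dominant for $g_i$, then $G_g-T$ is dominant for $g$.
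\end{thm}

The choice $T_i=-\Lambda g_i$ accounts for a cosmological constant. The choice $T_i=G_{g_i}$ bears on the backreaction problem, which asks what effective stress-energy $G_g-T$ small scale inhomogeneities can create. Burnett \cite{Burnett} studied limits of vacuum metrics with uniformly bounded first derivatives, and conjectured that they solve the massless Einstein--Vlasov system. Huneau and Luk \cite{HL} proved this in generalized wave coordinates, under quantitative bounds on derivatives. Green and Wald \cite{GW}, also assuming bounded first derivatives, allowed matter obeying the weak energy condition and showed that the effective tensor is traceless and obeys that condition too. Whether such hypotheses are appropriate has been disputed \cite{Buchert}. Theorem \ref{thm-T} shows that, in vacuum or with bounded matter, the effective tensor is dominant with no assumption on derivatives.

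We know of no earlier result of this kind for the dominant energy condition. For the strong energy condition, which is a bound on Ricci curvature, stability results are available through optimal transport \cite{CM}. We do not decide whether uniform limits of vacuum metrics have traceless Einstein tensor, or whether the weak energy condition alone is closed.

The proof rests on an a priori estimate. Let $\eta=-dt^2+dx^2$ be the Minkowski metric, $\Omega_R=[-R,R]^{1+n}$, and $Q_r(y)=y+(-r,r)^n$. Spinors are trivialized as in Section \ref{sec-spin}.

\begin{thm} \label{thm-reg}
For $n\ge3$ and $\delta>0$ there is $\epsilon>0$ with the following property. Let $g$ be a smooth metric on $\Omega_{110}$ that satisfies the dominant energy condition and $|g-\eta|\le\epsilon$. Then, on every cube $\{t\}\times Q_r(y)\subset\Omega_{10}$ and for every constant unit spinor $\psi_0$, there is a spinor $\psi$ with
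$$ \fint_{Q_r(y)} \big( r^2|\nabla\psi|^2+|\psi-\psi_0|^2 \big)\, dx \le\delta . $$
Here $\nabla$ is the spacetime connection in the directions tangent to the cube.
\end{thm}

We prove this by induction on the scale, for a class of slices that is stable under cutting and pasting. The energy condition enters through Witten's identity \cite{Witten}, whose flux term takes the place of \eqref{eq-poly}. The missing control on the second fundamental form is recovered by integrating over several families of parallel hyperplanes, a device suggested by the slicing formula of \cite[Theorem 1.3]{MP}.

\section{Spinors along a spacelike slice} \label{sec-spin}

This section collects the identities and the algebra used in the rest of the paper.

\medskip
\noindent{\bf Setting}: Let $\Cl$ be the real Clifford algebra of $\R^{1,n}$, with $X^2=-\eta(X,X)$ and standard generators $\gamma_0,\dots,\gamma_n$. Let $\Cl^+$ be its even part. We write $\psi\mapsto\bar\psi$ for the anti-automorphism that fixes vectors, $\tr\psi$ for the scalar part of $\psi$, and $|\psi|$ for the norm in which the monomials are orthonormal. The letter $C$ denotes constants that depend only on $n$.

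Let $g$ be a smooth metric on a subset of $\R^{1+n}$, with $|g-\eta|$ small. The endomorphism $\gamma=(\eta^{-1}g)^{1/2}$ satisfies $\eta(\gamma(X),\gamma(Z))=g(X,Z)$, and we view $\gamma(X)$ as an element of $\Cl$. A \emph{spinor} is a $\Cl$-valued function, and a \emph{frame} is a $\Cl^+$-valued function. The spin connection is $\nabla_X\psi=\p_X\psi+\Gamma(X)\psi$, where $\Gamma$ is the bivector-valued $1$-form with
$$\p_X(\gamma(Z))+[\Gamma(X),\gamma(Z)]=\gamma(\nabla_XZ).$$
It commutes with right multiplication by constants.

\medskip
Since $\bar\Gamma=-\Gamma$, we have
\be \label{eq-metric}
\p_X(\bar\psi\phi)=\overline{\nabla_X\psi}\,\phi+\bar\psi\,\nabla_X\phi .
\ee
If $X$ and $Z$ commute, the absence of torsion gives
\be \label{eq-torsion}
\begin{split}
&\p_X\big(\bar\psi\gamma(Z)\psi\big)-\p_Z\big(\bar\psi\gamma(X)\psi\big)=B(X,Z)-B(Z,X),\\
&\text{where } B(X,Z)=\overline{\nabla_X\psi}\,\gamma(Z)\psi+\bar\psi\gamma(Z)\nabla_X\psi .
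\end{split}
\ee
The point of these formulas is that $\Gamma$ appears in them only through $\nabla$.

Let $\Sigma$ be a spacelike hypersurface with future unit normal $\nu$. Fix a future unit timelike vector $Y\in\R^{1,n}$; we take $Y=\gamma_0$ unless stated otherwise. The form
$$ \la\psi,\phi\ra=\tr\big(Y\bar\psi\,\gamma(\nu)\phi\big) $$
is symmetric and positive definite. Indeed, it is the Euclidean product if $Y=\gamma(\nu)=\gamma_0$, and left and right multiplication by the spin group reduces to this case. Hence the vector $X_\psi$ defined by $-g(X_\psi,Z)=\tr(Y\bar\psi\gamma(Z)\psi)$ is future causal or zero. At a point where $\psi=1$, we have $\gamma(X_\psi)=Y$.

Let $\{e_a\}$ be orthonormal and tangent to $\Sigma$. The operator $D=\sum_a\gamma(e_a)\nabla_{e_a}$ is elliptic and formally self-adjoint. Witten's identity \cite{Witten, Nester, PT}, which holds in any Clifford module, reads
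\be \label{eq-Witten}
\int_\Sigma\chi\Big(|\nabla\psi|_g^2-|D\psi|_g^2+\tfrac12G_g(\nu,X_\psi)\Big)d\sigma
=-\int_\Sigma\la\psi,\nabla_Z\psi+\gamma(Z)D\psi\ra\,d\sigma .
\ee
Here $\chi\in C_c^\infty(\Sigma)$, $Z$ is the gradient of $\chi$ on $\Sigma$, the norms $|\cdot|_g$ come from $\la\cdot,\cdot\ra$, and only tangential derivatives occur.

\begin{remark}
Take $\Sigma=\{t=0\}$ and $\psi=1$, and let $\chi$ approach the characteristic function of a polyhedron. To first order in $g-\eta$, the right side of \eqref{eq-Witten} becomes a quarter of the ADM flux. By the computation in \cite[Section 3]{MP}, this is half of \eqref{eq-poly}.
\end{remark}

\begin{lma} \label{lem-alg}
Let $\{X_j\}$ be a basis of a subspace $P\subset\R^{1,n}$. Suppose $A_j\in\Cl^+$ satisfy
\be \label{eq-alg}
\bar A_j+A_j=0,\qquad \bar A_jX_k+X_kA_j=\bar A_kX_j+X_jA_k .
\ee
If $P=\R^{1,n}$, then all $A_j$ vanish. If $P$ is a spacelike hyperplane with normal $\nu$, then each $A_j$ is a bivector in $\nu\wedge\R^{1,n}$.
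\end{lma}

\begin{proof}
The conditions are tensorial, so we may assume that $\{X_j\}$ is part of an orthonormal basis. For $A$ even, respectively odd, let $\iota_kA=X_kA-AX_k$, respectively $X_kA+AX_k$. Up to a factor $\pm2$, $\iota_k$ deletes $X_k$ from the monomials that contain it, and it kills all other monomials. These operators anticommute. By \eqref{eq-alg}, $\iota_kA_j=\iota_jA_k$. Thus $\iota_l\iota_kA_j$ is skew in $l,k$ and symmetric in $k,j$, so it is zero. Each monomial of $A_j$ therefore contains at most one factor from $P$. Since $A_j$ is even and has no scalar part, the lemma follows.
\end{proof}

Fix $0<w\le\delta$. Throughout, $\delta$ is any number that is sufficiently small in terms of $n$; the number $w$ will be chosen in Section \ref{sec-all}. Let $V=[-\frac1{2n},\frac1{2n}]^n$ and $Q_r=Q_r(0)$.

\begin{definition}
A \emph{slice} is the graph $\Sigma=\{t=u(x)\}$ of a smooth function on $\R^n$ whose gradient $\p u$ takes values in some closed coordinate cube of side $w$ contained in $V$. Spinors on $\Sigma$ are regarded as functions of $x$. We put $Z_j=\p_j+(\p_ju)\p_t$, $\nabla_j=\nabla_{Z_j}$ and $|\nabla\psi|^2=\sum_j|\nabla_j\psi|^2$. For $Q=Q_r(y)$, let
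$$ \Theta(\Sigma,Q)=\inf_{\Psi\in H^1(Q,\Cl^+)}\fint_Q\big(r^2|\nabla\Psi|^2+|\Psi-1|^2\big)\,dx . $$
\end{definition}

Every hyperplane $\Sigma_{c,v}=\{t=c+v\cdot x\}$ with $v\in V$ is a slice. The class of slices and the quantity $\Theta$ are invariant under translations and dilations. On a slice, the norms $|\cdot|$ and $|\cdot|_g$, and the measures $dx$ and $d\sigma$, are uniformly comparable.

For frames $\Psi_k$ and a partition of unity $\{\zeta_k\}$,
\be \label{eq-partition}
\nabla\Big(\sum\zeta_k\Psi_k\Big)=\sum\zeta_k\nabla\Psi_k+\sum d\zeta_k\,(\Psi_k-1).
\ee
Consequently, for $m\ge1$,
\be \label{eq-patch}
\Theta(\Sigma,Q_r(y))\le Cm^2\sup_{y'\in Q_r(y)}\Theta(\Sigma,Q_{r/m}(y')).
\ee

\section{Estimates on a single slice} \label{sec-one}

\noindent{\bf Assumptions}: We consider two conditions on a smooth metric $g$ on $\Omega_{10}$.
\begin{itemize}
\item[(H1)] $|g-\eta|\le\delta$, and $\Theta(\Sigma,Q)\le\delta$ whenever the part of a slice $\Sigma$ over a cube $Q$ lies in $\Omega_{10}$.
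\item[(H2)] $G_g-T$ is dominant for a continuous tensor $T$ with $|T|\le\delta$.
\end{itemize}
Condition (H1) will be the induction hypothesis. Set
$$ p=2+\frac2n,\qquad q=\frac{2p}{p+2}\in(1,2),\qquad \delta'=\delta^{(p-2)/3},\qquad N(t)=\min\{t^2,t^q\}. $$
Since $2q\le p\le4$ and $\frac q2+\frac qp=1$, for $a,b\ge0$ we have
\be \label{eq-N}
\begin{gathered}
N(a+b)\le C\big(N(a)+N(b)\big),\qquad N(b^2)\le b^p,\\
N(ab)\le (ab)^q\le a^2+b^p,\qquad b^2\le N(b)+b^p .
\end{gathered}
\ee
For $v\in V$, let $\nu_v$ be the future $\eta$-unit normal of $\Sigma_{0,v}$. Let $\Pi_v$ be the orthogonal projection of $\Cl^+$ whose kernel is the space $\nu_v\wedge\R^{1,n}$ of infinitesimal boosts.

The next proposition is in the spirit of the rigidity estimates of John \cite{John} and of Friesecke, James and M\"uller \cite{FJM}. Its last part controls everything except boosts.

\begin{prop} \label{prop-one}
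Assume {\rm (H1)}, and suppose the part of a slice $\Sigma=\{t=u(x)\}$ over $Q=Q_r(y)$ lies in $\Omega_{10}$. Let $\|\cdot\|_m$ be the $L^m$ norm for the normalized measure on $Q$, and let $\psi_Q$ be the mean of $\psi$.
\begin{itemize}
\item[a)] Every spinor $\psi\in H^1(Q)$ satisfies
$\|\psi-\psi_Q\|_p\le C\big(r\|\nabla\psi\|_2+\sqrt\delta\,|\psi_Q|\big)$.
\item[b)] If $\Psi=1+\xi$ is a frame with $|\xi_Q|\le\delta^{1/3}$ and $r\|\nabla\Psi\|_2\le1$, then
$$\|\xi\|_p^p\le C\big(r^2\|\nabla\Psi\|_2^2+\delta'\|\xi\|_2^2\big).$$
\item[c)] If moreover $v\in V$ and $|\p u-v|\le n\delta$, then
$$\|\Pi_v(\xi-\xi_Q)\|_2^2\le C\big(\omega^2+r^2\|\nabla\Psi\|_2^2+\delta'\|\xi\|_2^2\big),$$
where $\omega=\sup_Q|\p u-v|+\osc_{x \in Q}\, g(u(x),x)$.
\end{itemize}
\end{prop}

\begin{proof}
By scaling, let $r=1$. On a dyadic subcube $Q'$ of radius $r'$, choose a frame $\Psi'$ for which the integral defining $\Theta(\Sigma,Q')$ is at most $2\delta$. Apply the $L^1$ Poincar\'e inequality to $\bar\Psi'\psi$, using \eqref{eq-metric}, and estimate $\bar\Psi'\psi-\psi$ by Cauchy--Schwarz. This gives
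\be \label{eq-sharp}
\fint_{Q'}|\psi-\psi_{Q'}|\le Cr'\Big(\fint_{Q'}|\nabla\psi|^2\Big)^{1/2}+C\sqrt\delta\Big(\fint_{Q'}|\psi|^2\Big)^{1/2}.
\ee
Let $I(x)=\sup_{Q'\ni x}r'(\fint_{Q'}|\nabla\psi|^2)^{1/2}$. Summing over all dyadic cubes and using $p<\frac{2n}{n-2}$, we get
$$ \|I\|_p^p\le C\sum_{k\ge0}2^{-k(n+p-np/2)}\|\nabla\psi\|_2^p\le C\|\nabla\psi\|_2^p . $$
Put $\phi=\psi-\psi_Q$. Let $\mathcal M$ be the dyadic maximal operator on $Q$, and $\phi^\#$ the dyadic sharp function. By \eqref{eq-sharp} and the bound $\phi^\#\le2\mathcal M|\phi|$,
$$ \phi^\#\le CI+C\sqrt\delta\,(\mathcal M|\phi|^2)^{1/2}+C\min\big\{\mathcal M|\phi|,\sqrt\delta\,|\psi_Q|\big\}. $$
The dyadic Fefferman--Stein inequality \cite{FS} states that $\|\phi\|_p\le C\|\phi^\#\|_p$, as $\phi$ has mean zero. Since $\mathcal M$ is bounded on $L^{p/2}$ and $\delta$ is small, the middle term can be absorbed:
$$ \|\phi\|_p\le C\|\nabla\psi\|_2+C\big\|\min\{\mathcal M|\phi|,\sqrt\delta\,|\psi_Q|\}\big\|_p . $$
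This proves a). For b), use $\min\{a,b\}^p\le a^2b^{p-2}$, the boundedness of $\mathcal M$ on $L^2$, and $|\xi_Q|^p\le\delta'\|\xi\|_2^2$.

For c), let $X_j=\gamma_j+v_j\gamma_0$. Then
\begin{align*}
\bar\Psi\Psi&=1+\bar\xi+\xi+O(|\xi|^2),\\
\bar\Psi\gamma(Z_j)\Psi&=\text{constant}+\bar\xi X_j+X_j\xi+O(\omega+\delta|\xi|+|\xi|^2).
\end{align*}
Insert these in \eqref{eq-metric} and \eqref{eq-torsion}. We find that $A_j=\p_j\xi$ satisfies the linear system \eqref{eq-alg} up to terms $\sum_k\p_kF_k+F'$, where
\be \label{eq-F}
|F|\le C(\omega+\delta|\xi|+|\xi|^2),\qquad |F'|\le C|\nabla\Psi|(1+|\xi|).
\ee
By Lemma \ref{lem-alg}, $\Pi_vA_j$ is a linear function of the expressions required to vanish in \eqref{eq-alg}. Its coefficients can be bounded uniformly in $v$, since a bounded boost reduces matters to $v=0$. So $f=\Pi_v(\xi-\xi_Q)$ satisfies $\p_jf=\sum_k\p_kF_{jk}+F'_j$, with new $F,F'$ obeying \eqref{eq-F}.

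Bogovski\u{\i}'s operator $\mathcal B$ is a right inverse of the divergence that maps mean zero functions in $L^m(Q)$ boundedly to $W_0^{1,m}(Q)$, for all $1<m<\infty$ \cite[Section III.3]{Galdi}. Testing with $\mathcal B\varphi$ shows that $f$ is the image of $(F,F')$ under a linear operator bounded on both $L^2$ and $L^q$. Split $(F,F')$ into the parts where its norm is at most $1$ and greater than $1$. With \eqref{eq-N}, this yields
$$ \int_Q N(|f|)\le C\int_Q N(|F|)+N(|F'|)\le C\big(\omega^2+\delta^2\|\xi\|_2^2+\|\nabla\Psi\|_2^2+\|\xi\|_p^p\big). $$
Now c) follows from $|f|^2\le N(|f|)+|f|^p$ and b).
\end{proof}

From here on, norms are taken with respect to Lebesgue measure.

\begin{lma} \label{lem-Dirac}
Assume {\rm (H1)} and {\rm (H2)}. On a slice with $|u(0)|\le1$, every $\phi\in H_0^1(Q_1)$ satisfies
$$ \|\phi\|_{L^2}+\|\nabla\phi\|_{L^2}\le C\|D\phi\|_{L^2}. $$
If $\rho'<\rho\le1$ and $D\psi=0$ in $Q_\rho$, then $\|\nabla\psi\|_{L^2(Q_{\rho'})}\le C(\rho-\rho')^{-1}\|\psi\|_{L^2(Q_\rho)}$.
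\end{lma}

\begin{proof}
Extend $\phi$ by zero to $Q_2$. Then $|\phi_{Q_2}|\le C\|\phi-\phi_{Q_2}\|_{L^p(Q_2)}$, so Proposition \ref{prop-one} a) gives $\|\phi\|_{L^2}\le C\|\nabla\phi\|_{L^2}$. By (H2), $G_g(\nu,X_\phi)\ge-C\delta|\phi|^2$. The first claim now follows from \eqref{eq-Witten}. For the second, apply the first to $\psi$ times a cutoff function.
\end{proof}

\section{Integration over families of hyperplanes} \label{sec-planes}

We now show that, under (H1), uniform convergence of the metrics forces the connections to converge on most hyperplanes. No energy condition is used in this section.

\medskip
\noindent{\bf Setting}: The metrics $g_i$ satisfy (H1) and converge uniformly on $\Omega_{10}$ to a smooth metric $\mathring g$ with $\|\mathring g-\eta\|_{C^{n+2}}\le\delta$. Objects belonging to $\mathring g$ carry a ring.

\begin{prop} \label{prop-generic}
There are sets $W_i\subset[-1,1]\times V$, whose complements in $[-1,1]\times V$ have measure tending to zero, with the following property along any subsequence. Suppose $(c_i,v_i)\in W_i$ converges to $(c,v)$, and $\psi_i$ are spinors on $\Sigma_{c_i,v_i}$ with $\psi_i$ and $\nabla^{g_i}\psi_i$ bounded in $L^2(Q_1)$. Then, after passing to a further subsequence, there is a spinor $\psi\in H^1(Q_1)$ on $\Sigma_{c,v}$ with
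$$ \psi_i\to\psi\quad\text{and}\quad \nabla^{g_i}\psi_i\rightharpoonup\mathring\nabla\psi\quad\text{in } L^2(Q_1). $$
\end{prop}

Choose $s=s_i\to0$, negative powers of $2$, with $|g_i-\mathring g|\le s$. We assume $i$ is large and drop it from the notation. Let
$$ \vartheta=\frac1{40(n+2)^2},\qquad \beta=\frac{\vartheta}{4(n+2)},\qquad U=(-3,3)\times Q_2 . $$

\begin{lma} \label{lem-frames}
For every $v\in V$ there is a frame $\Psi^v=1+\xi^v$ on $U$, of class $H^1$ on each hyperplane of slope $v$, such that $a^v_j=\nabla_{\p_j+v_j\p_t}\Psi^v$ satisfies
$$ \|\xi^v\|_{L^2(U)}+s\|a^v\|_{L^2(U)}\le Cs^{1-\beta}. $$
These functions depend measurably on $v$.
\end{lma}

\begin{proof}
Given a hyperplane $\Sigma$ and a cube $Q$ of radius $r$, let $\Psi_{\Sigma,Q}$ minimize $\int_Q|\nabla\Psi|^2$ among frames with mean $1$. By Proposition \ref{prop-one} a), the minimizer exists, is unique, and depends continuously on $\Sigma$ in $H^1(Q)$. Put
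$$ E(\Sigma,Q)=r^2\fint_Q|\nabla\Psi_{\Sigma,Q}|^2,\qquad J(\Sigma,Q)=\fint_Q|\Psi_{\Sigma,Q}-1|^2 . $$
A frame that almost attains $\Theta(\Sigma,Q)$ has mean $1+O(\sqrt\delta)$. Multiplying it on the right by the inverse of its mean shows $E\le C\delta$. Then $J\le C\delta$ by Proposition \ref{prop-one} a).

\medskip
\noindent{\bf Step 1}. \emph{Decay of $E$.} On each of the $2^n$ dyadic children of $Q$, the mean of $\Psi_{\Sigma,Q}$ is $1+O(\sqrt\delta)$. Normalizing as above, we see that the average of $E$ over the children is at most $\frac14(1+C\sqrt\delta)E(\Sigma,Q)$. For small $\delta$ this is at most $2^{-2+2\beta}E(\Sigma,Q)$.

Let $\mathcal Y=s\mathbb Z^n\cap\overline{Q_2}$. Each $Q_s(y)$ with $y\in\mathcal Y$ is a dyadic subcube of one of the cubes $Q_4(y_0)$, $y_0\in\{0,s\}^n$. By iteration,
\be \label{eq-Edecay}
\sum_{y\in\mathcal Y}s^nE(\Sigma_{c,v},Q_s(y))\le Cs^{2-2\beta}\qquad\text{for }|c|\le6,\ v\in V .
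\ee

\medskip
\noindent{\bf Step 2}. \emph{Comparison of three families.} Fix $Q=Q_s(y)$ with $y\in\mathcal Y$. Write $E_y(b,v)$ and $J_y(b,v)$ for the values of $E$ and $J$ on the hyperplane of slope $v$ through $(b,y)$. For each $v$, the minimizers on these parallel hyperplanes form a frame on the cylinder $[-5,5]\times Q$.

Given $v$ and $j$, choose distinct indices $k,l\ne j$; this uses $n\ge3$. Let $v^1=v$, and obtain $v^2,v^3\in V$ by changing $v_k$, respectively $v_l$, by $\pm\frac1{2n}$. The three normals $\nu_{v^m}$ are uniformly independent. A bivector divisible by three independent vectors is zero, so
\be \label{eq-three}
|A|\le C\sum_{m=1}^3|\Pi_{v^m}A|\qquad\text{for all }A\in\Cl^+ .
\ee
Let $\Psi_m=1+\xi_m$ be the frame of the $m$-th family and $a_m$ its covariant derivative along that family. Write $|\xi|=\sum|\xi_m|$ and $|a|=\sum|a_m|$. The vector $Z=\p_j+v_j\p_t$ is tangent to all three families, and \eqref{eq-metric} gives
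\be \label{eq-compare}
\p_Z\big(\bar\Psi_1(\xi_1-\xi_m)\big)=a_1(Z)-a_m(Z)+O(|a||\xi|).
\ee
Let $\ell$ be a segment that crosses the cylinder in the direction $Z$, and let $z,z'\in\ell$. For almost every $\ell$ we may integrate \eqref{eq-compare} from $z$ to $z'$, apply $\Pi_{v^m}$, and use \eqref{eq-three}. The result is
$$ |\xi_1(z)-\xi_1(z')|\le C\sum_{z''\in\{z,z'\}}\Big(\sum_m|\Pi_{v^m}\xi_m|+|\xi|^2\Big)(z'')+C\fint_\ell s|a|(1+|\xi|). $$
By \eqref{eq-N} and Jensen's inequality, it follows that
$$ |\xi_1(z)-\xi_1(z')|^2\le C\Big(K(z)+K(z')+\fint_\ell K\Big),\qquad K=\sum_m|\Pi_{v^m}\xi_m|^2+|\xi|^p+s^2|a|^2 . $$
The variance of a function on a cube is bounded by the sum over $j$ of its mean square differences along segments in the $j$-th direction. We use this on each hyperplane of slope $v$ with $|b|\le\rho$ and integrate in $b$. The region swept out is covered by the hyperplanes of slope $v^m$ with $|b|\le\rho+s$. On these we estimate the terms of $K$ by Proposition \ref{prop-one} b) and c), with $\omega\le Cs$. For $\rho\le5-s$ we obtain
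\be \label{eq-window}
\int_{-\rho}^\rho J_y(b,v)\,db\le C\sum_{v'}\int_{-\rho-s}^{\rho+s}\big(s^2+E_y(b,v')+\delta'J_y(b,v')\big)\,db ,
\ee
where $v'$ runs over at most $3n$ slopes that depend only on $v$.

\medskip
\noindent{\bf Step 3}. \emph{Absorption.} Let $f(\rho)=\sup_{v\in V}\int_{-\rho}^\rho\sum_{y\in\mathcal Y}s^nJ_y(b,v)\,db$. For small $\delta$, \eqref{eq-Edecay} and \eqref{eq-window} give $f(\rho)\le Cs^{2-2\beta}+\frac12f(\rho+s)$. Since $f(5)\le C$,
$$ f(4)\le Cs^{2-2\beta}+C2^{-1/s}\le Cs^{2-2\beta}. $$
Finally, take a partition of unity $\{\zeta_y\}$ on $Q_2$ subordinate to the cubes $Q_s(y)$, with $|d\zeta_y|\le C/s$. On each hyperplane $\Sigma$ of slope $v$, set $\Psi^v=\sum\zeta_y\Psi_{\Sigma,Q_s(y)}$. The lemma follows from \eqref{eq-partition}.
\end{proof}

For a constant vector $X$ tangent to the hyperplanes of slope $v$, define
$$ A^v(X)=\nabla_X\Psi^v-\mathring\Gamma(X),\qquad A^v_j=A^v(\p_j+v_j\p_t). $$
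We call a distribution on $U$ \emph{negligible} if its value on each $\varphi\in C_c^1(U)$ is at most $Cs^{1/2}\|\varphi\|_{C^1}$ in norm.

\begin{lma} \label{lem-weak}
$A^v_j$ is negligible for every $v\in V$.
\end{lma}

\begin{proof}
By Lemma \ref{lem-frames}, a function that is $O(|\xi|+|\xi|^2+s)$ has negligible first derivatives, and a function that is $O(|a|(|\xi|+s))$ is negligible. Apply \eqref{eq-metric} and \eqref{eq-torsion} to our frames, and subtract the same identities for $\mathring g$ and the constant frame $1$. If $X$ is tangent to the families $v$ and $v'$, and $Z$ is tangent to the family $v$, we find that
\begin{gather*}
\overline{A^v(X)}+A^{v'}(X)\qquad\text{and}\\
\overline{A^v(X)}\mathring\gamma(Z)+\mathring\gamma(Z)A^v(X)-\overline{A^v(Z)}\mathring\gamma(X)-\mathring\gamma(X)A^v(Z)
\end{gather*}
are negligible. In particular, so is $A^v(X)-A^{v'}(X)$.

Let $v^0=v$, and obtain $v^k\in V$, $1\le k\le n$, by changing $v_k$ by $\pm\frac1{2n}$. Let $X_0,\dots,X_n$ be the basis dual to the covectors $dt-v^k\cdot dx$. Put $A_\mu=A^{v^k}(X_\mu)$ for some $k\ne\mu$; up to a negligible term, the choice of $k$ does not matter. Any two of the $X_\mu$ are tangent to a common family. Therefore the $A_\mu$ satisfy \eqref{eq-alg}, for the basis $\{\mathring\gamma(X_\mu)\}$ of $\R^{1,n}$, up to negligible terms. By Lemma \ref{lem-alg}, this linear system is injective at each point, so it has a left inverse with $C^1$ bounded coefficients. Hence all $A_\mu$ are negligible. The vectors $X_1,\dots,X_n$ span the hyperplane of slope $v$, and the lemma follows.
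\end{proof}

Lemma \ref{lem-weak} still allows $A^v$ to oscillate rapidly from one hyperplane to the next. For most $v$ this is ruled out by an elementary form of velocity averaging \cite{GLPS}. For $F\in L^2(U)$, extended by zero, let
$$ \Rd F(c,v)=\int F(c+v\cdot x,x)\,dx . $$

\begin{lma} \label{lem-Radon}
Fix $j$ and $v_j$, and let $v'$ denote the other components of $v\in V$. Then
$$ \iint|\p_c\Rd F|^2\,dc\,dv'\le C\|F\|_{L^2(U)}^2 . $$
\end{lma}

\begin{proof}
Let $\hat F(\lambda,x)$ be the Fourier transform of $F$ in $t$. The Fourier transform of $\Rd F$ in $c$ is $\int\hat F(\lambda,x)e^{\sqrt{-1}\lambda v\cdot x}dx$. Its squared $L^2(dv')$ norm is at most $C\|\hat F(\lambda,\cdot)\|_{L^2}^2$ by Cauchy--Schwarz. It is also at most $C|\lambda|^{1-n}\|\hat F(\lambda,\cdot)\|_{L^2}^2$, by Plancherel's theorem in the variables other than $x_j$. Multiply by $\lambda^2$ and integrate, using $n\ge3$.
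\end{proof}

\begin{lma} \label{lem-slice-weak}
For $\varphi\in C_c^1(Q_2)$,
$$ \int_{[-1,1]\times V}|\Rd(\varphi A^v_j)(c,v)|\,dc\,dv\le Cs^{1/8}\|\varphi\|_{C^1}. $$
\end{lma}

\begin{proof}
Assume $\|\varphi\|_{C^1}=1$ and fix $v_j$. Let $v^*$ have the same $j$-th component as $v$ and all other components zero. Put $F=\varphi A^{v^*}_j$. The identity \eqref{eq-compare} applies to $\Psi^v$ and $\Psi^{v^*}$, with $Z=\p_j+v_j\p_t$. Integration by parts on each $\Sigma_{c,v}$ gives
$$ \int_{-1}^1|\Rd(\varphi A^v_j)-\Rd F|\,dc\le Cs^{1-2\beta}. $$
Let $(\Rd F)_\tau$ be the mollification of $\Rd F$ in $c$ at scale $\tau$. Lemma \ref{lem-Radon} bounds $\Rd F-(\Rd F)_\tau$ by $C\tau s^{-\beta}$ in $L^2(dc\,dv')$. For $|c|\le1$, $(\Rd F)_\tau$ is the value of $A^{v^*}_j$ on a test function of $C^1$ norm at most $C\tau^{-2}$. By Lemma \ref{lem-weak}, it is bounded by $Cs^{1/2}\tau^{-2}$. Take $\tau=s^{1/6}$ and integrate in $v_j$.
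\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-generic}]
Fix $\varphi_0\in C_c^\infty(Q_2)$ equal to $1$ on $Q_{3/2}$. Let $\varphi_k=\varphi_0e^{\sqrt{-1}\pi k\cdot x/2}$ for $k\in\mathbb Z^n$. Define $W_i$ as the set of $(c,v) \in [-1,1]\times V$ such that, on $\Sigma_{c,v}$,
$$ \|\xi^v\|_{L^2(Q_2)}+s\|a^v\|_{L^2(Q_2)}\le s^{1-2\beta},\qquad \sum_{j,k}\frac{|\Rd(\varphi_kA^v_j)(c,v)|}{(1+|k|)^{n+2}}\le s^{1/9}. $$
By Lemmas \ref{lem-frames} and \ref{lem-slice-weak} and Chebyshev's inequality, the measure of the complement tends to zero. We now work on $\Sigma_{c,v}$ with $(c,v)\in W_i$, and omit $v$. Expansion in Fourier series shows that
\be \label{eq-good}
\Big|\int\varphi A_j\,dx\Big|\le Cs^{1/9}\|\varphi\|_{C^{n+2}}\qquad\text{for }\varphi\in C_c^\infty(Q_{3/2}).
\ee

Suppose $\|\psi\|_{L^2(Q_1)}+\|\nabla\psi\|_{L^2(Q_1)}\le1$. Then $\|\psi\|_{L^p(Q_1)}\le C$ by Proposition \ref{prop-one} a). Let $\varphi\in C_c^1(Q_1)$ with $\|\varphi\|_{C^1}\le1$. By \eqref{eq-metric}, the gradient of $\varphi\bar\Psi\psi$ has $L^1$ norm at most $Cs^{-2\beta}$. Also $\|\varphi\bar\Psi\psi-\varphi\psi\|_{L^1}\le Cs^{1-2\beta}$. Thus mollification at a scale $\tau\ge s$ changes $\varphi\psi$ by at most $C\tau s^{-2\beta}$ in $L^1$. Interpolating with $L^p$, we get
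\be \label{eq-moll}
\|\varphi\psi-(\varphi\psi)_\tau\|_{L^2}\le C(\tau s^{-2\beta})^{1/(n+2)} .
\ee
With $\tau=s^{1/(20n+20)}$, \eqref{eq-good} and \eqref{eq-moll} give
$$ \Big|\int\bar A_j\,\varphi\psi\,dx\Big|\le Cs^{1/9}\tau^{-2n-2}+Cs^{-2\beta}(\tau s^{-2\beta})^{1/(n+2)}\le Cs^\vartheta . $$
Now \eqref{eq-metric}, applied to $\bar\Psi\psi$, can be written as
$$ \p_j\psi+\mathring\Gamma(Z_j)\psi-\nabla_j\psi=\bar A_j\psi+\bar\xi\,\nabla_j\psi-\p_j(\bar\xi\psi). $$
Therefore, for all $\varphi\in C_c^1(Q_1)$,
\be \label{eq-conn}
\Big|\int\varphi\big(\p_j\psi+\mathring\Gamma(Z_j)\psi-\nabla_j\psi\big)\,dx\Big|\le Cs^\vartheta\|\varphi\|_{C^1}.
\ee

We apply this to $\psi_i$, first taking $\varphi$ to be a mollifying kernel at scale $\tau_i=s_i^{\vartheta/(n+1)}$. It shows that $(\psi_i)_{\tau_i}$ is bounded in $H^1_{\rm loc}(Q_1)$. Since $\tau_is_i^{-2\beta}\to0$, \eqref{eq-moll} gives $\psi_i-(\psi_i)_{\tau_i}\to0$ in $L^2_{\rm loc}(Q_1)$. By Rellich's theorem and the $L^p$ bound, a subsequence of $\psi_i$ converges in $L^2(Q_1)$ to some $\psi$. Finally, \eqref{eq-conn} identifies the weak limit of $\nabla^{g_i}\psi_i$ as $\mathring\nabla\psi$.
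\end{proof}

\section{Energy flux in the limit}

We keep the setting of Section \ref{sec-planes}. In addition, we assume that each $g_i$ satisfies (H2) with a tensor $T_i$, and that $T_i$ converges as distributions to a continuous tensor $\mathring T$.

\begin{prop} \label{prop-energy}
The sets $W_i$ in Proposition \ref{prop-generic} can be chosen so that the following holds whenever $(c_i,v_i)\in W_i$ converges to $(c,v)$.
\begin{itemize}
\item[a)] At each point of $\Sigma_{c,v}$ over $Q_{1/2}$, we have $(G_{\mathring g}-\mathring T)(\mathring\nu,X)\ge0$ for all future timelike $X$.
\item[b)] If $\mathring g=\eta$ and $\mathring T=0$, then along a subsequence there are frames $\Phi_i$ on $\Sigma_{c_i,v_i}$ with $\Phi_i\to1$ and $\nabla^{g_i}\Phi_i\to0$ in $L^2(Q_{1/2})$.
\end{itemize}
\end{prop}

\begin{proof}
For $\varphi\in C_c^\infty(Q_2)$, the functions $F_i=\varphi(T_i-\mathring T)$ are bounded and tend weakly to zero in $L^2(U)$. Mollifying in $c$ and using Lemma \ref{lem-Radon}, we see that $\Rd F_i\to0$ in $L^2([-1,1]\times V)$. By a diagonal argument over a countable dense set of $\varphi$, we may shrink $W_i$ so that the restriction of $T_i$ to $\Sigma_{c_i,v_i}$ converges weakly-$*$ in $L^\infty(Q_1)$ to the restriction of $\mathring T$ to $\Sigma_{c,v}$.

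On $\Sigma_{c_i,v_i}$, (H1) provides a frame $\Psi_i^0$ with $\Psi_i^0-1$ and $\nabla\Psi_i^0$ of size at most $C\sqrt\delta$ in $L^2(Q_1)$. By Lemma \ref{lem-Dirac}, some odd spinor $\phi_i\in H_0^1(Q_1)$ minimizes $\int|\Psi_i^0-D\phi|_{g_i}^2\,d\sigma_i$. The frame $\Psi_i=\Psi_i^0-D\phi_i$ solves $D\Psi_i=0$. Moreover,
$$ \int|D\phi_i|_{g_i}^2\,d\sigma_i=\int\la D\Psi_i^0,\phi_i\ra\,d\sigma_i\le C\sqrt\delta\,\|D\phi_i\|_{L^2}, $$
so that $\|\Psi_i-1\|_{L^2(Q_1)}\le C\sqrt\delta$. By Lemma \ref{lem-Dirac}, $\nabla\Psi_i$ is bounded in $L^2_{\rm loc}(Q_1)$.

Apply Proposition \ref{prop-generic} to $\Psi_i$ times cutoff functions. Along a subsequence, $\Psi_i\to\Psi$ and $\nabla\Psi_i\rightharpoonup\mathring\nabla\Psi$ in $L^2_{\rm loc}(Q_1)$. Hence $\mathring D\Psi=0$. By interior elliptic estimates for $\mathring D(\Psi-1)=-\mathring D1$, the frame $\Psi$ is smooth and $|\Psi-1|\le C\sqrt\delta$ on $Q_{3/4}$. In particular, it is invertible there.

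Fix a constant $z\in\Cl^+$, any future unit timelike $Y$, and $0\le\chi\in C_c^\infty(Q_1)$. Put $\psi_i=\Psi_iz$ and $\psi=\Psi z$. The right side of \eqref{eq-Witten} for $(g_i,\psi_i)$ pairs a strongly convergent factor with a weakly convergent one. It therefore converges to the right side for $(\mathring g,\psi)$. Since $X_{\psi_i}\to X_\psi$ in $L^1_{\rm loc}$, the integrals $\int\chi T_i(\nu_i,X_{\psi_i})\,d\sigma_i$ also converge to their counterpart. We conclude that
\be \label{eq-defect}
\begin{split}
\frac12\int\chi\,(G_{\mathring g}-\mathring T)(\mathring\nu,X_\psi)\,d\mathring\sigma
=\lim_{i\to\infty}\Big[&\int\chi|\nabla\psi_i|^2_{g_i}\,d\sigma_i-\int\chi|\mathring\nabla\psi|^2_{\mathring g}\,d\mathring\sigma\\
&+\frac12\int\chi\,(G_{g_i}-T_i)(\nu_i,X_{\psi_i})\,d\sigma_i\Big].
\end{split}
\ee
By weak lower semicontinuity and (H2), the limit is nonnegative. As $\chi$ is arbitrary, $(G_{\mathring g}-\mathring T)(\mathring\nu,X_\psi)\ge0$ pointwise. Given $x_0\in Q_{1/2}$, choose $z=\Psi(x_0)^{-1}$. Then $\mathring\gamma(X_\psi)=Y$ at $x_0$, which proves a).

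In case b), take $z=1$. The left side of \eqref{eq-defect} is zero, so $\nabla\Psi_i\to\p\Psi$ strongly in $L^2_{\rm loc}(Q_1)$. The frames $\Phi_i=\Psi_i\Psi^{-1}$ have the required properties.
\end{proof}

\section{Frames on arbitrary slices} \label{sec-all}

It remains to establish (H1). The induction step must treat every slice, whereas Proposition \ref{prop-energy} covers only most hyperplanes. We paste a small piece of the given slice into one of these hyperplanes. The new slice has almost no energy flux through its outer part, and we then argue as in the rigidity case of the positive mass theorem.

\begin{prop} \label{prop-improve}
There are $r_0\in(0,1)$ and $C_0$, depending only on $n$, and $\epsilon=\epsilon(n,\delta,w)\in(0,\delta]$, such that the following holds. If $g$ satisfies {\rm (H1)} and {\rm (H2)} with $|g-\eta|\le\epsilon$ and $|T|\le\epsilon$, then
$$ \Theta(S,Q_{r_0})\le C_0w^2 $$
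for every slice $S$ through the origin.
\end{prop}

\begin{proof}
Consider metrics $g_i\to\eta$ satisfying (H1) and (H2) with $T_i\to0$, both uniformly, and slices $S_i=\{t=u_i(x)\}$ with $u_i(0)=0$. It suffices to show that $\limsup\Theta(S_i,Q_{r_0})\le Cw^2$ along some subsequence. We pass to subsequences without further mention. The number $r=(4n+6)r_0\le\frac1{24}$ will be fixed in Step 2.

\medskip
\noindent{\bf Step 1}. \emph{Pasting.} Let $m_i$ be the center of a cube of side $w$ in $V$ that contains the values of $\p u_i$. We may assume $m_i\to v$. Choose $(c_i,v_i)\in W_i$ converging to $(0,v)$. Let $\Sigma_i=\Sigma_{c_i,v_i}$, and let $\Phi_i$ be given by Proposition \ref{prop-energy} b).

Choose smooth functions $f,h$ on $\R$ and $\chi_0$ on $\R^n$ such that
\begin{itemize}
\item $f(t)=t$ for $|t|\le r_0$, $0\le f'\le1$, and $f'(t)=0$ for $|t|\ge2r_0$;
\item $0\le h\le1$, $h(t)=1$ for $|t|\le2r_0$, $h(t)=0$ for $|t|\ge r/2$, and $|h'|\le(2nr_0)^{-1}$;
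\item $\chi_0=0$ on $Q_{r/2}$ and $\chi_0=1$ outside $Q_r$.
\end{itemize}
With $\tilde u_i=u_i-m_i\cdot x$, define
$$ u_i'=m_i\cdot x+\tilde u_i\big(f(x_1),\dots,f(x_n)\big)\prod_{j}h(x_j)+\chi_0\,\big(c_i+(v_i-m_i)\cdot x\big). $$
We have $|\p_j\tilde u_i|\le w/2$, and hence $|\tilde u_i|\le nwr_0$ on $\overline{Q_{2r_0}}$. Since $f'h'=0$, each partial derivative of the middle term is at most $w/2$ in absolute value. The last term tends to zero in $C^1$, and it vanishes wherever the middle term does not. So, for large $i$, the graph $S_i'$ of $u_i'$ is a slice. It agrees with $S_i$ over $Q_{r_0}$ and with $\Sigma_i$ outside $Q_r$. From now on we work on $S_i'$.

\medskip
\noindent{\bf Step 2}. \emph{A frame with vanishing energy.} Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $Q_{2r}$, $\chi=1$ outside $Q_{3r}$, and $|d\chi|\le C/r$. Let $\Psi_i$ minimize $\int_{Q_{1/4}}|D\Psi|_{g_i}^2\,d\sigma_i$ among frames in $\chi\Phi_i+H_0^1(Q_{1/4})$. Extend it by $\Phi_i$ to $Q=Q_{1/2}$. By Lemma \ref{lem-Dirac}, the minimizer exists, and $\Psi_i$ and $\nabla\Psi_i$ are bounded in $L^2(Q)$.

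The spinor $\zeta_i=D\Psi_i$ satisfies $D\zeta_i=0$ in $Q_{1/4}$. Let $L=\lim\|\zeta_i\|_{L^2(Q_{1/4})}$. Apply \eqref{eq-Witten} to $\Psi_i$ with a cutoff function that is supported in $Q$ and equals $1$ on $Q_{1/4}$. The flux term involves only $\Phi_i$, so it tends to zero. Since $T_i\to0$, we get
\be \label{eq-eL}
\limsup\|\nabla\Psi_i\|_{L^2(Q)}\le CL .
\ee
Let $\kappa=n(\frac12-\frac1p)>0$. H\"older's inequality, Proposition \ref{prop-one} a) and Lemma \ref{lem-Dirac} give
\be \label{eq-spread}
\|\zeta_i\|_{L^2(Q_{3r})}\le Cr^\kappa\|\zeta_i\|_{L^p(Q_{1/8})}\le Cr^\kappa\|\zeta_i\|_{L^2(Q_{1/4})}.
\ee

Multiply $\Psi_i-\Phi_i$ by a smooth function that vanishes near $\overline{Q_r}$ and equals $1$ outside $Q_{2r}$. Extended by zero, the product is a spinor on $\Sigma_i$, so Proposition \ref{prop-generic} applies to it. Thus, outside $Q_{2r}$, $\Psi_i-\Phi_i$ converges in $L^2$ to a compactly supported $H^1$ function. By \eqref{eq-eL}, the gradient of this function has $L^2$ norm at most $CL$ there. Hardy's inequality on $\R^n\setminus Q_{2r}$ gives
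\be \label{eq-Hardy}
\limsup r^{-1}\|\Psi_i-\Phi_i\|_{L^2(Q_{3r}\setminus Q_{2r})}\le CL .
\ee
Now test the equation $D\zeta_i=0$ with $\chi(\Psi_i-\Phi_i)\in H_0^1(Q_{1/4})$. As $D\Phi_i\to0$,
$$ \int_{Q_{1/4}}\chi|\zeta_i|^2\le Cr^{-1}\|\zeta_i\|_{L^2(Q_{3r})}\|\Psi_i-\Phi_i\|_{L^2(Q_{3r}\setminus Q_{2r})}+o(1). $$
Together with \eqref{eq-spread} and \eqref{eq-Hardy}, this yields $L^2\le Cr^\kappa L^2$, with $C$ independent of $r$. We fix $r=r(n)$ so that $Cr^\kappa<1$. Then $L=0$, and therefore
\be \label{eq-parallel}
\nabla\Psi_i\to0\ \text{ in }L^2(Q),\qquad \Psi_i\to1\ \text{ in }L^2(Q\setminus Q_{1/4}).
\ee

\medskip
\noindent{\bf Step 3}. \emph{The distance from $\Psi_i$ to $1$.} Write $\Psi_i=1+\xi$ and $\|\cdot\|=\|\cdot\|_{L^2(Q)}$. By \eqref{eq-parallel} and Proposition \ref{prop-one} a), $|\xi_Q|+\|\xi\|\le C\sqrt\delta$ for large $i$. So Proposition \ref{prop-one} c) applies, with $\omega\le Cw+o(1)$. Since $\xi\to0$ on $Q\setminus Q_{1/4}$, it also bounds $\Pi_v\xi_Q$, and we obtain
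\be \label{eq-nonboost}
\|\Pi_v\xi\|^2\le Cw^2+C\delta'\|\xi\|^2+o(1).
\ee

The boosts are controlled by the quadratic terms in \eqref{eq-metric} and \eqref{eq-torsion}. By \eqref{eq-metric} and \eqref{eq-parallel}, $\bar\Psi_i\Psi_i\to1$ in $L^1(Q)$. Hence
\be \label{eq-q0}
\int_Q(\bar\xi+\xi+\bar\xi\xi)\,dx=o(1).
\ee
Let $\theta_j=\bar\Psi_i\gamma(Z_j)\Psi_i-\gamma_j-(\p_ju_i')\gamma_0$. By \eqref{eq-torsion} and \eqref{eq-parallel}, $\p_k\theta_j-\p_j\theta_k\to0$ in $L^1(Q)$, and $\theta_j\to0$ in $L^1(Q\setminus Q_{1/4})$. Take $k\ne j$, and test with a function in $C_c^\infty(Q)$ that equals $x_k$ on $Q_{1/4}$. This shows $\int_Q\theta_j\,dx\to0$. Let $e_1,\dots,e_n$ be an $\eta$-orthonormal basis of $\Sigma_{0,v}$. Because $|\p u_i'-v|\le Cw$, we deduce
\be \label{eq-q1}
\int_Q(\bar\xi e_j+e_j\xi+\bar\xi e_j\xi)\,dx=O(w\|\xi\|)+o(1).
\ee
Multiply \eqref{eq-q1} by $e_j^{-1}$, subtract \eqref{eq-q0}, and take scalar parts. The linear terms cancel. Summing over $j$, we find
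\be \label{eq-q2}
\int_Q\mathcal Q(\xi)\,dx\le Cw\|\xi\|+o(1),\qquad \mathcal Q(\xi)=\sum_j\tr\big(\bar\xi\,(e_j\xi e_j^{-1}-\xi)\big).
\ee
Conjugation by $e_j$ fixes $\nu_ve_k$ for $k\ne j$, and changes the sign of $\nu_ve_j$. Also $(\nu_ve_k)^2=1$. Hence $\mathcal Q(\sum b_k\nu_ve_k)=2\sum b_k^2$, so $\mathcal Q$ is positive definite on $\ker\Pi_v$. It follows that $|\xi|^2\le C\mathcal Q(\xi)+C'|\Pi_v\xi|^2$, with $C$ and $C'$ depending only on $n$. By \eqref{eq-nonboost} and \eqref{eq-q2},
$$ \|\xi\|^2\le Cw\|\xi\|+Cw^2+C\delta'\|\xi\|^2+o(1). $$
For small $\delta$, this gives $\limsup\|\xi\|^2\le Cw^2$. Restricting $\Psi_i$ to $Q_{r_0}$ and using \eqref{eq-parallel} finishes the proof.
\end{proof}

\begin{prop} \label{prop-reg}
For every sufficiently small $\delta$ there are $w,\epsilon \in (0,\delta]$ such that the following holds. If $g$ is smooth on $\Omega_{110}$, $|g-\eta|\le\epsilon$, and $G_g-T$ is dominant for a continuous $T$ with $|T|\le\epsilon$, then $g$ satisfies {\rm (H1)}.
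\end{prop}

\begin{proof}
Choose $w\le\delta$ so that $C(80/r_0)^2C_0w^2\le\delta$, where $C$ is the constant in \eqref{eq-patch}. Let $\epsilon$ be given by Proposition \ref{prop-improve}. Put $d(z)=110-|z|_\infty$, and consider the statement
$$ P(\lambda):\quad \Theta(S,Q_s(x))\le\delta\ \text{ for all slices $S$, all }z=(t,x)\in S,\text{ and all } 0<s\le\lambda d(z). $$
Since $g$ is smooth, the constant frame $1$ shows that $P(\lambda)$ holds for some $\lambda>0$, depending on $g$. We claim that $P(\lambda)$ implies $P(2\lambda)$ if $\lambda\le\frac1{10}$.

Let $z'=(t',x')\in S$ and $0<\rho\le\lambda d(z')/20$. On the box $z'+\rho\,\Omega_{10}$ we have $\lambda d\ge\lambda d(z')/2\ge10\rho$. So, by $P(\lambda)$, the metric with components $g_{\mu\nu}(z'+\rho\,\cdot)$ satisfies (H1). The rescaling multiplies the components of $G_g$ by $\rho^2\le1$, and we rescale $T$ in the same way. Proposition \ref{prop-improve} gives
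\be \label{eq-small}
\Theta(S,Q_{r_0\rho}(x'))\le C_0w^2 .
\ee
Now let $z=(t,x)\in S$ and $s\le2\lambda d(z)$. Every point $z'$ of $S$ over $Q_s(x)$ has $d(z')\ge d(z)/2$, so \eqref{eq-small} holds there with $\rho=s/80$. By \eqref{eq-patch} and the choice of $w$, $\Theta(S,Q_s(x))\le\delta$. This proves the claim.

Hence $P(\frac1{10})$ holds. Since $d\ge100$ on $\Omega_{10}$, (H1) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-reg}]
Apply Proposition \ref{prop-reg} with $T=0$ and a smaller $\delta$. Let $\Psi$ almost attain $\Theta$ on the given cube, and take $\psi=\Psi\psi_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-T}]
Fix a small $\delta$, and take $w$ and $\epsilon$ from Proposition \ref{prop-reg}. Let $\nu$ be a $g$-unit timelike vector at a point of $M$. Choose coordinates centered there with $g=\eta$ and $\p_t=\nu$ at the origin. After dilating the coordinates and multiplying all the metrics by the same constant, we may assume that, on $\Omega_{110}$,
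$$ \|g-\eta\|_{C^{n+2}}\le\epsilon/2\qquad\text{and}\qquad |T_i|\le\epsilon . $$
For large $i$ we then have $|g_i-\eta|\le\epsilon$. So $g_i$ satisfies (H2), and it satisfies (H1) by Proposition \ref{prop-reg}.

The complements of the sets $W_i$ have measure tending to zero, so there are $(c_i,v_i)\in W_i$ converging to $(0,0)$. At the origin, the normal of $\Sigma_{0,0}$ is $\nu$. Proposition \ref{prop-energy} a) gives $(G_g-T)(\nu,X)\ge0$ for every timelike $X$ in the same half of the light cone as $\nu$. By continuity, $G_g-T$ is dominant. This proves Theorem \ref{thm-T}, and with it Theorem \ref{thm-main}.
\end{proof}

\end{document}
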